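\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in,a4paper]{geometry}
\usepackage{titlesec}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\titleformat{\section}[block]{\normalfont\scshape\filcenter}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propn}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sP}{\mathscr P}
\newcommand{\sC}{\mathscr C}
\newcommand{\cK}{\mathcal K}
\newcommand{\bx}{\mathbf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\Var}{\operatorname{Var}}

\title{Average Distortion and Nearest Neighbour Search\\ in the $2$-Wasserstein Space}
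\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that nearest neighbour search among clouds of $s$ points, compared in the $2$-Wasserstein distance, can be performed in sublinear time with approximation factor $O(\sqrt{\log s})$ in every dimension. The main step is an efficiently computable Lipschitz map into Euclidean space which preserves distances on average up to this factor, and we show that no Lipschitz map does better. The map comes from a substitute for the squared Wasserstein distance which has no cusps along acceleration-free curves.
\end{abstract}

\section{Introduction}

\subsection{Nearest Neighbour Search and Main Result.}
Let $\sC_s(\R^d)$ denote the set of \emph{clouds} $\frac1s\sum_{a=1}^s\delta_{x_a}$ in $\R^d$. In nearest neighbour search, one preprocesses $N$ clouds so that a cloud close to a given query can be found in time much smaller than $N$. For the distance $W_1$ this problem is well developed. Solutions with polylogarithmic approximation go back to Charikar \cite{Charikar} and to Indyk and Thaper \cite{IT}, and Jayaram, Waingarten and Zhang \cite{JWZ} achieve the factor $\log s$ in every dimension, up to powers of $\log\log s$.

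The corresponding problem for $W_2$ is raised by Andoni, Naor and Neiman in \cite{ANN16}. They point out that no non-trivial algorithm is known and, as an explanation, prove lower bounds for embeddings and sketches of $W_2$ over $\R^3$. The best published guarantee that we know of is of order $\sqrt s$, up to logarithms, and follows from the inequalities $W_1\le W_2\le\sqrt s\,W_1$ on $\sC_s(\R^d)$. In Section \ref{sec:search}, we prove the following theorem. Running times refer to the model of Definition \ref{model}, and $s\ge2$ throughout.

\begin{theorem}\label{searchtheorem}
Let $\varepsilon\in(0,1)$, let $r>0$ and let $P\subset\sC_s(\R^d)$ have $N\ge2$ elements. In expected time $(Nsd)^{O(1)}$, one can build a random data structure of size $N^{1+\varepsilon}(sd)^{O(1)}$ with the following property. If $q\in\sC_s(\R^d)$ satisfies $\min_{\mu\in P}W_2(q,\mu)\le r$ then, with probability at least $\frac23$, the structure returns $\nu\in P$ such that
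\[
W_2(q,\nu)\le \frac{C\sqrt{\log s}}{\varepsilon}\,r .
\]
Each query takes time $N^{\varepsilon}(sd)^{O(1)}\log N$. The constant $C$ and all exponents $O(1)$ are universal.
\end{theorem}

In particular, the approximation factor does not depend on $N$, on $d$, or on the ratio between the largest and smallest distances in the data.

\subsection{Strategy of Proof - Theorem \ref{searchtheorem}.}
The data structure is a family of decision trees. At each node, either most of the remaining data lies in a small ball, whose centre answers all nearby queries, or we find a random cut which divides the data in a balanced way and rarely separates two close measures. This scheme is classical (cf. \cite{HIM}), and the difficulty lies in finding the cut.

The cut may depend on the data. Consequently, it is enough to have a Lipschitz map into Euclidean space which keeps the given clouds apart \emph{on average}. This principle is due to Andoni, Naor, Nikolov, Razenshteyn and Waingarten \cite{ANNRW}. It was developed for explicit embeddings by Kush, Nikolov and Tang \cite{KNT} and by Andoni and Cheikhi \cite{AC}, who turn an average distortion $D$ into an approximation factor $O(D^3)$. In Lemma \ref{cutlemma}, we give a self-contained version which is linear in $D$.

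\subsection{Average Distortion.}
The geometric content of the manuscript is contained in the next two theorems, which are proven in Section \ref{sec:embedding}.

\begin{theorem}\label{averagetheorem}
There is a universal constant $c\in(0,1)$ such that, for all $\mu_1,\dots,\mu_n\in\sC_s(\R^d)$, there exists a $1$-Lipschitz map $f$ from $(\sP_2(\R^d),W_2)$ into a Euclidean space which satisfies
\begin{equation}\label{averageinequality}
\sum_{i,j=1}^n|f(\mu_i)-f(\mu_j)|^2\ \ge\ \frac{c}{\log s}\sum_{i,j=1}^nW_2^2(\mu_i,\mu_j).
\end{equation}
Moreover, $f$ can be found in expected time $(nsd)^{O(1)}$, is described by $(sd)^{O(1)}$ numbers, and can be evaluated at any element of $\sC_s(\R^d)$ in time $(sd)^{O(1)}$.
\end{theorem}

\begin{theorem}\label{sharptheorem}
For every $s$, there exist $d$ and $\mu_1,\dots,\mu_n\in\sC_s(\R^d)$, not all equal, such that every $1$-Lipschitz map $f$ from $\{\mu_1,\dots,\mu_n\}$ into a Hilbert space satisfies
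\[
\sum_{i,j=1}^n|f(\mu_i)-f(\mu_j)|^2\ \le\ \frac{400}{\log_2 s}\sum_{i,j=1}^nW_2^2(\mu_i,\mu_j).
\]
\end{theorem}

Theorem \ref{averagetheorem} is a Wasserstein counterpart of the average John theorem of Naor \cite{Naor}, which concerns the square root of a finite-dimensional norm. Theorem \ref{sharptheorem} is an application of a construction of Khot and Naor \cite{KN}, and we include it to show that the factor is the right one. A dependence on $s$ is needed even when $d=3$, since the square root of every finite metric embeds almost isometrically in $\sP_2(\R^3)$ \cite{ANN18}. The classical linearisations of Wasserstein space are known to be bi-H\"older on large subsets (see Letrouit and M\'erigot \cite{LM}), but such bounds do not control ratios of distances at small scales.

\subsection{Strategy of Proof - Theorem \ref{averagetheorem}.}
Fix finitely many sites in $\R^d$ and identify measures on these sites with their vectors of weights $w$. A natural candidate for $f(\mu)$ is $\sqrt\lambda\,w$, where $w$ minimises $W_2^2(\mu,w)+\lambda|w-w^0|^2$. This candidate is not Lipschitz with a uniform constant (Example \ref{cuspexample}).

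We describe the failure in terms taken from Parker's study of convexity on the Wasserstein space \cite{Parker}. Parker moves the atoms of a discrete measure along straight lines and observes that the only obstruction to passing from geodesics to these \emph{acceleration-free} curves is a cusp at a time when particles collide. A differentiable function has no such cusps. Its convexity is therefore described by a first-order inequality along arbitrary plans, which extends to all measures by density. Cavagnari, Savar\'e and Sodini \cite{CSS} obtained closely related results independently.

In our problem, the change in $w$ along an acceleration-free curve is controlled by the failure of convexity of the minimum value along that curve. The squared Wasserstein distance has concave cusps at collisions, so this failure is unbounded. We therefore add to the transport cost the squared distance from each particle to the barycentre of its destinations. This changes the cost by a factor of at most two, but forces colliding particles to have the same barycentre (Lemma \ref{collisionlemma}). The cusps disappear, the first-order convexity inequality holds along every acceleration-free curve between discrete measures (Lemma \ref{derivativelemma}), and the Lipschitz bound follows (Proposition \ref{lipschitzpropn}). Barycentric costs were introduced by Gozlan, Roberto, Samson and Tetali \cite{GRST}, combinations with the classical cost appear in \cite{ABC}, and their regularising effect is known from the work of Gozlan and Juillet \cite{GJ}.

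It remains to choose $w^0$ and $\lambda$. As $\lambda$ increases through $O(d+\log s)$ dyadic values, the mean minimum value rises from almost zero to the order of the mean squared distance. Each increment is bounded by the variance of one of our Lipschitz maps, so one of these maps has large variance. Here $\lambda$ plays a role similar to that of the interpolation parameter in \cite{Naor}. Finally, a random rotation reduces the problem to dimension $O(\log s)$.

\subsection{A Note.}
We use the acceleration-free curves of \cite{Parker}, but our function is explicit enough that the required inequalities can be proven directly, and no result of that paper is assumed. The optimality in Theorem \ref{sharptheorem} concerns embeddings, and we claim no lower bound for arbitrary data structures. We have also made no attempt to reduce the exponent of $s$ in the running times, which is large.

\section{Notation and Preliminaries}

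\subsection{Notation.}
The set $\sP_2(\R^d)$ consists of the Borel probability measures on $\R^d$ with finite second moment, and $W_2^2(\mu,\nu)$ is the minimum of $\int|x-y|^2\,d\gamma$ over plans $\gamma$ with marginals $\mu$ and $\nu$. A measure is \emph{discrete} if its support is finite. Discrete measures are dense in $(\sP_2(\R^d),W_2)$. Between two elements of $\sC_s(\R^d)$, some optimal plan is a matching of the atoms, and this matching can be computed in time $(sd)^{O(1)}$.

The symbol $|\cdot|$ denotes a Euclidean norm or the cardinality of a set, and balls are closed. Given a finite list, $\E_i$ denotes the average over its indices. For vectors $v_i$ with mean $\bar v$, we write
\[
\Var(v_i):=\E_i|v_i-\bar v|^2=\min_v\E_i|v_i-v|^2=\tfrac12\E_{i,j}|v_i-v_j|^2 .
\]

\subsection{Preliminaries.}
We first recall the curves studied in \cite{Parker}, and then a standard estimate for random projections.

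\begin{defn}
A curve $[0,1]\ni t\mapsto\mu_t\in\sP_2(\R^d)$ is \emph{acceleration-free} if, for some plan $\gamma\in\sP_2(\R^d\times\R^d)$, each $\mu_t$ is the image of $\gamma$ under $(x,y)\mapsto(1-t)x+ty$. The plan need not be optimal.
\end{defn}

\begin{lemma}[{\cite[Lemma 2.2]{DG}, with $\beta=\frac14$}]\label{projectionlemma}
Let $k\le d$, let $v\in\R^d$ and let $\Pi$ consist of $k$ fixed rows of a uniformly random orthogonal matrix. Then $|\Pi v|^2\ge\frac{k}{4d}|v|^2$ with probability at least $1-e^{-k/4}$.
\end{lemma}

\begin{defn}\label{model}
We work in the real RAM model, with unit cost for arithmetic, square roots, rounding, and uniform or Gaussian samples. Solving a convex quadratic program with $m$ variables and linear constraints in total is charged $m^{O(1)}$ operations.
\end{defn}

For rational data, convex quadratic programs can be solved exactly in time polynomial in their bit length \cite{KTK}. We do not track bit lengths.

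\section{Lipschitz Maps from Acceleration-Free Curves}\label{sec:embedding}
This section contains the proofs of Theorems \ref{averagetheorem} and \ref{sharptheorem}. We first construct a family of Lipschitz maps on $\sP_2(\R^k)$. We then choose a member of this family with large variance and remove the dependence on the dimension. The section closes with an example which shows the effect of a cusp.

\subsection{A Transport Cost Without Cusps.}
Fix a finite family of sites $(z_\alpha)_{\alpha\in I}$ in $\R^k$, not necessarily distinct, and a non-empty closed convex set $\cK$ of probability vectors in $\R^I$. For $w\in\cK$, let $\nu_w:=\sum_\alpha w_\alpha\delta_{z_\alpha}$. Fix also $\lambda>0$ and $w^0\in\R^I$.

Consider a discrete measure written as $\mu=\sum_{i=1}^l m_i\delta_{x_i}$ with $m_i>0$, where the points $\bx=(x_1,\dots,x_l)$ are allowed to coincide. We equip $(\R^k)^l$ with the inner product $\langle\bx,\bx'\rangle:=\sum_im_i\,x_i\cdot x_i'$ and its norm $\|\cdot\|$.

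\begin{defn}\label{costdefn}
An \emph{allocation} is a matrix $\pi=(\pi_{i\alpha})$ whose rows $\pi_i$ are probability vectors and for which $w(\pi):=\sum_im_i\pi_i$ belongs to $\cK$. Its barycentres are $b_i(\pi):=\sum_\alpha\pi_{i\alpha}z_\alpha$, and its energy is
\begin{equation}\label{energy}
E(\bx,\pi):=\sum_{i,\alpha}m_i\pi_{i\alpha}|x_i-z_\alpha|^2+\|\bx-b(\pi)\|^2+\lambda|w(\pi)-w^0|^2 .
\end{equation}
\end{defn}

The allocations form a non-empty compact convex set which does not depend on $\bx$. Expanding the squares gives
\begin{equation}\label{expansion}
E(\bx,\pi)=2\|\bx\|^2-4\langle\bx,b(\pi)\rangle+\sum_{i,\alpha}m_i\pi_{i\alpha}|z_\alpha|^2+\|b(\pi)\|^2+\lambda|w(\pi)-w^0|^2 .
\end{equation}
The first lemma shows that a minimiser does not distinguish between particles which have collided.

\begin{lemma}\label{collisionlemma}
If $\pi$ minimises $E(\bx,\cdot)$ then every allocation $\pi'$ satisfies
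\begin{equation}\label{strongconvexity}
E(\bx,\pi')\ge E(\bx,\pi)+\|b(\pi')-b(\pi)\|^2+\lambda|w(\pi')-w(\pi)|^2 .
\end{equation}
Moreover, the minimum value $F(\mu)$ and the vector $w[\mu]:=w(\pi)$ depend only on $\mu$, and there is a map $b[\mu]$ on the support of $\mu$, also depending only on $\mu$, such that $b_i(\pi)=b[\mu](x_i)$ for all $i$.
\end{lemma}

\begin{proof}
Since $b$ and $w$ are linear, $\tau\mapsto E(\bx,\pi+\tau(\pi'-\pi))$ is a polynomial of degree at most two. Its derivative at $\tau=0$ is non-negative by minimality, and the coefficient of $\tau^2$ is the sum of the last two terms of \eqref{strongconvexity}. Taking $\tau=1$ proves \eqref{strongconvexity}. In particular, all minimisers have the same $b$ and $w$.

Now compare the given representation of $\mu$ with the reduced one, in which each atom is listed once. Repeating the rows of an allocation for the reduced representation gives an allocation for $\bx$ with the same energy and the same $w$. Conversely, given an allocation for $\bx$, replace the rows of each group of coincident particles by their mass-weighted mean. This preserves the first and third terms of \eqref{energy} and, by Jensen's inequality, does not increase the second. Consequently, the two minimum values agree, and repeating the rows of a reduced minimiser gives a minimiser for $\bx$. The uniqueness of $b$ and $w$ completes the proof.
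\end{proof}

We can now differentiate $F$ along acceleration-free curves, including at collision times.

\begin{lemma}\label{derivativelemma}
Let $t\mapsto\mu_t$ be the acceleration-free curve induced by a discrete plan $\gamma$, let $\phi(t):=F(\mu_t)$ and let $\ell^2:=\int|x-y|^2\,d\gamma$. Then $\phi$ is continuously differentiable on $[0,1]$ and
\begin{equation}\label{firstorder}
-4\ell^2\ \le\ \phi'(1)-\phi'(0)\ \le\ 4\ell^2-2\lambda\big|w[\mu_1]-w[\mu_0]\big|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\gamma=\sum_im_i\delta_{(x_i,x_i+v_i)}$ and $\bx(t):=\bx+t\bv$, so that $\|\bv\|=\ell$. Let $\pi^t$ minimise $E(\bx(t),\cdot)$ and let $b^t:=b(\pi^t)$. By Lemma \ref{collisionlemma}, $\phi(t)=E(\bx(t),\pi^t)$ and $w(\pi^t)=w[\mu_t]$ for every $t$, whether or not particles collide at that time. By \eqref{expansion}, every allocation $\pi$ satisfies
\begin{equation}\label{increment}
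E(\bx(t+h),\pi)-E(\bx(t),\pi)=4h\langle\bx(t)-b(\pi),\bv\rangle+2h^2\ell^2 .
\end{equation}
Apply \eqref{strongconvexity} at time $t$ with competitor $\pi^{t+h}$ and at time $t+h$ with competitor $\pi^t$. Adding the two inequalities and using \eqref{increment}, we obtain
\begin{equation}\label{monotone}
2\|b^{t+h}-b^t\|^2+2\lambda\big|w[\mu_{t+h}]-w[\mu_t]\big|^2\le4h\langle b^{t+h}-b^t,\bv\rangle .
\end{equation}
Consequently, $\|b^{t+h}-b^t\|\le2|h|\ell$.

By minimality, $\phi(t+h)-\phi(t)$ is at most the right-hand side of \eqref{increment} with $\pi=\pi^t$, and at least this expression with $\pi=\pi^{t+h}$. The two bounds differ by at most $8h^2\ell^2$. Hence $\phi$ has the continuous derivative $\phi'(t)=4\langle\bx(t)-b^t,\bv\rangle$, and
\[
\phi'(1)-\phi'(0)=4\ell^2-4\langle b^1-b^0,\bv\rangle .
\]
The lower bound in \eqref{firstorder} follows from $\|b^1-b^0\|\le2\ell$. The upper bound follows from \eqref{monotone} with $t=0$ and $h=1$.
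\end{proof}

The left inequality in \eqref{firstorder} is the first-order form of $(-4)$-convexity along acceleration-free curves. Together with the right inequality, it bounds the change in $w$.

\begin{propn}\label{lipschitzpropn}
The map $\mu\mapsto\frac12\sqrt\lambda\,w[\mu]$ extends to a $1$-Lipschitz map from $\sP_2(\R^k)$ to $\R^I$.
\end{propn}

\begin{proof}
Let $\mu_0,\mu_1$ be discrete and let $\gamma$ be an optimal plan between them. By \eqref{firstorder}, $2\lambda|w[\mu_1]-w[\mu_0]|^2\le8W_2^2(\mu_0,\mu_1)$. The extension exists because discrete measures are dense.
\end{proof}

For $w\in\cK$, let $T(\mu,w)$ be the minimum of the sum of the first two terms of \eqref{energy} over allocations with $w(\pi)=w$. Thus $w[\mu]$ is the unique minimiser of $T(\mu,w)+\lambda|w-w^0|^2$ on $\cK$. The minimum of the first term alone is $W_2^2(\mu,\nu_w)$ and, by Jensen's inequality, the second term never exceeds the first. Consequently,
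\begin{equation}\label{comparison}
W_2^2(\mu,\nu_w)\le T(\mu,w)\le2W_2^2(\mu,\nu_w).
\end{equation}

\subsection{Choice of Parameters and Proof of Theorem \ref{averagetheorem}.}
The sites will be obtained from a net whose mesh grows with the distance from the origin, as in the exponential grids of \cite{HM}.

\begin{lemma}\label{netlemma}
There is a set $U\subset\R^k$, containing $0$ and contained in the ball of radius $8\sqrt s$ about $0$, such that $|U|\le(3+\log_2s)\,200^k$ and every $u$ with $|u|\le2\sqrt s$ lies within $\frac1{16}\max(1,|u|)$ of $U$.
\end{lemma}

\begin{proof}
Let $J$ be the least integer with $2^J\ge2\sqrt s$. Let $U$ be the union, over $0\le j\le J$, of the points of the grid $2^j(16\sqrt k)^{-1}\mathbb Z^k$ with norm at most $2^{j+1}$. Given $u$, take the least $j\ge0$ with $|u|\le2^j$. The nearest point of the $j$-th grid belongs to $U$ and is within $2^j/32\le\frac1{16}\max(1,|u|)$ of $u$.

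The grid cubes centred at the selected points of the $j$-th grid lie in a ball of radius $3\cdot2^j$. The unit ball has volume at most $(2\pi e/k)^{k/2}$, so there are at most $(48\sqrt{2\pi e})^k\le200^k$ such points. Finally, $J+1\le3+\log_2s$ and $2^{J+1}\le8\sqrt s$.
\end{proof}

\begin{lemma}\label{variancelemma}
Let $\mu_1,\dots,\mu_n\in\sC_s(\R^k)$ and let $V:=\E_{i,j}W_2^2(\mu_i,\mu_j)$. There is a $1$-Lipschitz map $f$ from $\sP_2(\R^k)$ into a Euclidean space such that
\[
\Var(f(\mu_i))\ge\frac{c_1V}{k+\log s},
\]
where $c_1>0$ is universal. The map can be found in time $(ns2^k)^{O(1)}$. Its description has size $(s2^k)^{O(1)}$, and it can be evaluated on $\sC_s(\R^k)$ in time $(s2^k)^{O(1)}$.
\end{lemma}

\begin{proof}
The case $V=0$ is trivial so, after a dilation, we assume that $V=1$. Choose a member $\mu_*=\frac1s\sum_a\delta_{y_a}$ of the list such that $\E_ig_i^2\le1$, where $g_i:=W_2(\mu_i,\mu_*)$. With $U$ as in Lemma \ref{netlemma}, define
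\[
I:=\{1,\dots,s\}\times U,\qquad z_{(a,u)}:=y_a+u,\qquad \cK:=\Big\{w\ge0\ \Big|\ \sum_{u\in U}w_{(a,u)}=\tfrac1s\text{ for all }a\Big\},
\]
and let $M:=|I|$. To transport $\nu_w$ to $\nu_{w'}$, we may leave the weights $\min(w_\alpha,w'_\alpha)$ in place and move the remaining mass between sites with the same index $a$. Such sites are at most $16\sqrt s$ apart, and so
\begin{equation}\label{crudebound}
W_2^2(\nu_w,\nu_{w'})\le128s\sum_\alpha|w_\alpha-w_\alpha'|\le128s\sqrt M\,|w-w'|\qquad\text{for all }w,w'\in\cK.
\end{equation}

For $\lambda>0$, define
\begin{equation}\label{jointproblem}
\Psi(\lambda):=\min_{w_1,\dots,w_n\in\cK}\Big(\E_iT(\mu_i,w_i)+\lambda\Var(w_i)\Big).
\end{equation}
Let $(w_i^\lambda)$ be a minimiser with mean $\bar w^\lambda$, and let $f_\lambda$ be the map of Proposition \ref{lipschitzpropn} with $w^0=\bar w^\lambda$. The variance is the minimum of $\E_i|w_i-w^0|^2$ over $w^0$, so each $w_i^\lambda$ minimises $T(\mu_i,w)+\lambda|w-\bar w^\lambda|^2$ on $\cK$. Hence $f_\lambda(\mu_i)=\frac12\sqrt\lambda\,w_i^\lambda$. Using $(w_i^\lambda)$ as a competitor for $\Psi(2\lambda)$, we deduce that
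\begin{equation}\label{doubling}
\Psi(2\lambda)-\Psi(\lambda)\le\lambda\Var(w_i^\lambda)=4\Var(f_\lambda(\mu_i)).
\end{equation}

We next bound $\Psi$ from above for small $\lambda$. If $g_i\le2$, write $\mu_i=\frac1s\sum_a\delta_{y_a+u_a}$ according to an optimal matching with $\mu_*$. Then $|u_a|\le2\sqrt s$ for all $a$, and rounding each $u_a$ to $U$ gives $w_i\in\cK$ with $W_2^2(\mu_i,\nu_{w_i})\le(1+g_i^2)/256$. If $g_i>2$, choose $w_i\in\cK$ with $\nu_{w_i}=\mu_*$. In this case $g_i\le2(g_i-\E_jg_j)$, because $\E_jg_j\le1$. Since $\Var(w_i)\le\E_i|w_i|^2\le1$, it follows from \eqref{comparison} that
\begin{equation}\label{smalllambda}
\Psi(2^{-6})\le2\Big(\frac2{256}+4\Var(g_i)\Big)+\frac1{64}=\frac1{32}+8\Var(g_i).
\end{equation}

Now suppose that $\lambda\ge2^{18}s^2M$. By the triangle inequality, \eqref{comparison} and \eqref{crudebound},
\begin{align*}
1\le4\,\E_iW_2^2(\mu_i,\nu_{\bar w^\lambda})
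&\le8\,\E_iW_2^2(\mu_i,\nu_{w_i^\lambda})+8\,\E_iW_2^2(\nu_{w_i^\lambda},\nu_{\bar w^\lambda})\\
&\le8\Psi(\lambda)+1024s\sqrt{M\Psi(\lambda)/\lambda}\ \le\ 8\Psi(\lambda)+2\sqrt{\Psi(\lambda)} .
\end{align*}
Therefore $\Psi(\lambda)\ge\frac1{16}$. Let $L$ be the least integer with $2^{L-6}\ge2^{18}s^2M$, so that $L=O(k+\log s)$. Summing \eqref{doubling} and using \eqref{smalllambda}, we obtain
\[
\frac1{32}\le8\Var(g_i)+4\sum_{j=0}^{L-1}\Var\big(f_{2^{j-6}}(\mu_i)\big).
\]
Consequently, one of the $1$-Lipschitz maps $W_2(\cdot,\mu_*),f_{2^{-6}},\dots,f_{2^{L-7}}$ has variance at least $1/(32(8+4L))$. We take $f$ to be the one with the largest variance.

Finally, $M=(s2^k)^{O(1)}$, and $U$ can be listed one coordinate at a time in time polynomial in its size and $k$. Written in terms of allocations, \eqref{jointproblem} is a convex quadratic program of size $O(nsM)$. The map $f_\lambda$ is specified by $V$, $\mu_*$, $\lambda$ and $\bar w^\lambda$, and evaluating it at a cloud amounts to minimising \eqref{energy}, a convex quadratic program of size $O(sM)$.
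\end{proof}

\begin{proof}[Proof of Theorem \ref{averagetheorem}]
Let $V:=\E_{i,j}W_2^2(\mu_i,\mu_j)$, which we may assume to be positive, and let $k:=\lceil4\log(2s^2)\rceil$. By adding zero coordinates, we may assume that $k$ divides $d$. Split the rows of a uniformly random orthogonal matrix into blocks $\Pi_1,\dots,\Pi_{d/k}$ of $k$ rows each, and write $\Pi_h\mu$ for the image of $\mu$ under $\Pi_h$. Projecting an optimal plan shows that, for every choice of the matrix,
\begin{equation}\label{blocks}
\sum_hW_2^2(\Pi_h\mu,\Pi_h\nu)\le W_2^2(\mu,\nu)\qquad\text{for all }\mu,\nu\in\sP_2(\R^d).
\end{equation}

Fix $i,j$ and $h$. By Lemma \ref{projectionlemma} and a union bound, with probability at least $\frac12$, all $s^2$ differences $v$ between an atom of $\mu_i$ and an atom of $\mu_j$ satisfy $|\Pi_hv|^2\ge\frac k{4d}|v|^2$. Comparing the costs of all matchings, we then have $W_2^2(\Pi_h\mu_i,\Pi_h\mu_j)\ge\frac k{4d}W_2^2(\mu_i,\mu_j)$.

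Let $V_h:=\E_{i,j}W_2^2(\Pi_h\mu_i,\Pi_h\mu_j)$. The random variable $\sum_hV_h$ has expectation at least $V/8$ and, by \eqref{blocks}, is at most $V$. It is therefore at least $V/16$ with probability at least $\frac1{15}$, and we sample matrices until this happens.

Let $f_h$ be the map given by Lemma \ref{variancelemma} for the list $(\Pi_h\mu_i)_i$, and define $f(\mu):=(f_h(\Pi_h\mu))_h$. This map is $1$-Lipschitz by \eqref{blocks}, and
\[
\Var(f(\mu_i))\ge\frac{c_1}{k+\log s}\sum_hV_h\ge\frac{c_1V}{16(k+\log s)} .
\]
Since $k=O(\log s)$, this proves \eqref{averageinequality}. The computational claims follow from those of Lemma \ref{variancelemma}, because $2^k=s^{O(1)}$.
\end{proof}

\begin{remark}
Theorem \ref{averagetheorem} and the Euclidean Poincar\'e inequality show that clouds $\mu_1,\dots,\mu_n$ placed on the vertices of a regular graph with normalised spectral gap $\sigma>0$ satisfy
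\[
\E_{i,j}W_2^2(\mu_i,\mu_j)\le\frac{\log s}{c\,\sigma}\,\E_{i\sim j}W_2^2(\mu_i,\mu_j),
\]
where the last average is over edges. In a bounded-degree expander, the mean graph distance is of order $\log n$. Hence any embedding of the square root of its metric into $\sC_s(\R^d)$ with distortion $D$, such as those of \cite{ANN18}, requires $s\ge n^{\Omega(1/D^2)}$, whatever the dimension $d$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{sharptheorem}]
We follow \cite{KN}. Let $d:=2\lfloor\log_2s\rfloor$. For $\delta\le\frac12$, a Hamming ball of radius $\delta d$ in $\mathbb F_2^d$ has at most $2^{H(\delta)d}$ points, where $H$ is the binary entropy. Moreover, $H(\frac1{10})<\frac12$ and $H(\frac1{20})<0.29$.

Let $Z\subset\mathbb F_2^d$ be a maximal subspace whose non-zero elements have weight greater than $d/10$. By maximality, the balls of radius $d/10$ about $Z$ cover $\mathbb F_2^d$. Hence $G:=Z^\perp$ satisfies $|G|\le2^{d/2}\le s$. Let $\rho(x,y)$ be the Hamming distance between the cosets $x+G$ and $y+G$. For each $x$, the proportion of points $y$ with $\rho(x,y)\le d/20$ is at most $2^{-0.21d}<\frac34$, so the mean of $\rho$ is at least $d/80$.

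Regard $\mathbb F_2^d$ as $\{0,1\}^d\subset\R^d$. Let $\mu_x$ consist of $\lfloor s/|G|\rfloor$ copies of each point of $x+G$, with the remaining atoms placed at one fixed point, so distant that optimal matchings do not move them. Two cosets are matched optimally by a translation of $\mathbb F_2^d$. Therefore $W_2^2(\mu_x,\mu_y)=\theta\rho(x,y)$, where $\theta:=|G|\lfloor s/|G|\rfloor/s$.

If $f$ is $1$-Lipschitz, then $\varphi(x):=f(\mu_x)$ is $G$-invariant, so its Fourier transform is supported on $Z$. Writing $|\xi|$ for the weight of $\xi$, Parseval's identity gives
\[
\frac{4d}{10}\Var(\varphi(x))\le4\sum_{\xi}|\xi|\,|\hat\varphi(\xi)|^2=\sum_{a=1}^d\E_x|\varphi(x+e_a)-\varphi(x)|^2\le\theta d .
\]
Thus $\E_{x,y}|\varphi(x)-\varphi(y)|^2\le5\theta\le\frac{400}{d}\,\E_{x,y}W_2^2(\mu_x,\mu_y)$. We conclude since $d\ge\log_2s$.
\end{proof}

The following example shows that the barycentric term in Definition \ref{costdefn} cannot be omitted.

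\begin{example}\label{cuspexample}
Take the sites $\pm e_1,\pm e_2$ in $\R^2$, let $\cK$ contain all probability vectors and let $w^0$ be uniform. Consider $\mu_t:=\frac12(\delta_{te_1}+\delta_{-te_1})$ for $|t|\le\lambda/2$, an acceleration-free curve with a collision at $t=0$. The minimiser $w_t$ of $W_2^2(\mu_t,\nu_w)+\lambda|w-w^0|^2$ is unique, and hence symmetric. It therefore gives weight $\frac14+u$ to each of $\pm e_1$ and $\frac14-u$ to each of $\pm e_2$, where $u\in[-\frac14,\frac14]$ minimises
\[
1+t^2-|t|-4|t|u+4\lambda u^2 .
\]
Thus $u=|t|/(2\lambda)$, and the minimum value $1-|t|+(1-\lambda^{-1})t^2$ has a concave cusp at the collision. Moreover, $\sqrt\lambda\,|w_t-w^0|=\lambda^{-1/2}W_2(\mu_t,\mu_0)$ and $w_t=w^0$ when $t=0$. The Lipschitz constant is therefore unbounded as $\lambda\to0$.
\end{example}

\section{Balanced Cuts and Nearest Neighbour Search}\label{sec:search}
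In this section, we deduce Theorem \ref{searchtheorem} from Theorem \ref{averagetheorem}. The variance of the map $f$ may be produced by a few outlying clouds, in which case $f$ does not yield a balanced cut. We deal with this by removing the outliers and constructing a new map for the clouds which remain.

\subsection{Balanced Cuts.}
Let $D:=\sqrt{2c^{-1}\log s}\ge1$, with $c$ as in Theorem \ref{averagetheorem}, and let $\kappa:=1/3200$. Given a set $S\subset\sC_s(\R^d)$ with $n\ge1$ elements, let $R(S)$ be the least radius of a ball which is centred in $S$ and contains at least $3n/4$ elements of $S$.

\begin{lemma}\label{cutlemma}
Suppose that $R:=R(S)>0$. In expected time $(nsd)^{O(1)}$, one can sample a map $\chi\colon\sC_s(\R^d)\to\{0,1\}$ which takes each value on at least $\kappa n$ elements of $S$ and satisfies
\begin{equation}\label{separation}
\mathbb P\big(\chi(\mu)\ne\chi(\nu)\big)\le\frac{150D}{R}\,W_2(\mu,\nu)\qquad\text{for all }\mu,\nu\in\sC_s(\R^d).
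\end{equation}
The description of $\chi$ has size $(sd)^{O(1)}$, and $\chi$ can be evaluated in time $(sd)^{O(1)}$.
\end{lemma}

\begin{proof}
In each case, $\chi$ is the indicator function of $\{u>\tau\}$, where $u$ is real-valued and $\tau$ is uniform in an interval. Given $u$ and the interval, the probability of separating $\mu$ and $\nu$ is at most $|u(\mu)-u(\nu)|$ divided by the length of the interval.

Suppose first that the ball of radius $R/2$ about some $\mu_*\in S$ contains at least $n/4$ elements of $S$. Take $u:=W_2(\cdot,\mu_*)$ and $\tau\in(R/2,R)$. By the definition of $R$, more than $n/4$ elements satisfy $u>\tau$, and the conclusion follows.

We now assume that there is no such ball. Then every $A\subset S$ with $|A|\ge n/2$ has mean squared distance at least $R^2/8$. Setting $t:=R/(15D)$, Theorem \ref{averagetheorem} provides a $1$-Lipschitz map $f$ whose variance on $A$ satisfies
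\begin{equation}\label{largevariance}
\Var_A(f)\ge\frac{R^2}{8D^2}>24t^2 .
\end{equation}
Initially, let $A$ be the intersection of $S$ with a ball of radius $R$ which contains at least $3n/4$ of its elements. In each round, we construct $f$ for the current set $A$ and distinguish two cases.

\medskip\noindent\textbf{Case 1:} \emph{For every $\mu_*\in A$, at least $|A|/100$ elements $\mu\in A$ satisfy $|f(\mu)-f(\mu_*)|>t$.}

At least $n^2/400$ ordered pairs in $S$ are then separated by more than $t$ under $f$. Let $u:=\xi\cdot f$, where $\xi$ is a standard Gaussian vector. Each of these pairs is separated by at least $t/2$ under $u$ with probability greater than $\frac35$. Consequently, with probability at least $\frac15$, at least $n^2/800$ ordered pairs in $S$ are so separated. We sample $\xi$ until this event occurs. For the resulting conditional law, the expectation of $|u(\mu)-u(\nu)|$ is at most $5W_2(\mu,\nu)$.

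Let $a$ and $b$ be the $\lceil\kappa n\rceil$-th smallest and largest values of $u$ on $S$, counted with multiplicity. Fewer than $2\kappa n$ elements have a value outside $[a,b]$, so fewer than $4\kappa n^2=n^2/800$ ordered pairs involve such an element. Hence $b-a\ge t/2$. Taking $\tau\in(a,a+t/2)$ gives a balanced cut with separation probability at most $10W_2(\mu,\nu)/t$, which is \eqref{separation}. The construction ends here.

\medskip\noindent\textbf{Case 2:} \emph{For some $\mu_*\in A$, fewer than $|A|/100$ elements $\mu\in A$ satisfy $|f(\mu)-f(\mu_*)|>t$.}

The function $\psi:=|f(\cdot)-f(\mu_*)|$ is $1$-Lipschitz and is at most $2R$ on $A$. Let $p(l)$ be the proportion of $A$ on which $\psi>lt$, and let $\beta:=t^2/(4R^2)=1/(900D^2)$. We claim that some integer $l\ge1$ satisfies
\begin{equation}\label{goodlevel}
p(l+1)\ge\max\big(p(l)/2,\ \beta\big).
\end{equation}
If not, let $l_*\ge2$ be the least integer in this range with $p(l_*)<\beta$. Then $p(l)\le2^{1-l}$ for $1\le l<l_*$. Bounding the variance by the mean of $\psi^2$ on $A$, we find that
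\[
\Var_A(f)\le t^2+t^2\sum_{l\ge1}(l+1)^22^{1-l}+4R^2\beta=24t^2,
\]
which contradicts \eqref{largevariance}.

Choose $l$ as in \eqref{goodlevel}, record the $1$-Lipschitz function $(\psi-lt)_+$, and remove from $A$ all elements at which it is positive. This removes at least $\beta|A|$ and fewer than $n/100$ elements. Moreover, the recorded function exceeds $t$ on at least half of them.

\medskip
We repeat these rounds until either Case 1 occurs or at least $n/8$ elements have been removed. Fewer than $n/8+n/100$ elements are ever removed, so $|A|\ge n/2$ throughout, and there are $O(1/\beta)=O(\log s)$ rounds. If Case 1 never occurs, let $u$ be the maximum of the recorded functions. This function is $1$-Lipschitz, vanishes on the final set $A$, and exceeds $t$ on at least $n/16$ elements. Taking $\tau\in(0,t)$ gives a balanced cut which satisfies \eqref{separation}.

In all cases, $\chi$ is built from one distance function or from $O(\log s)$ maps given by Theorem \ref{averagetheorem}, and the computational claims follow.
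\end{proof}

\subsection{Proof of Theorem \ref{searchtheorem}.}
Let $Q:=150D/(\kappa\varepsilon)$. We build a random tree whose nodes carry non-empty subsets of $P$, starting with $P$ at the root and using fresh randomness at each node. A node with set $S$ has one of two types.

If $R(S)\le Qr$, the node stores the centre $\mu_*\in S$ of a ball of radius $Qr$ which contains at least $3|S|/4$ elements of $S$. The elements outside this ball, if there are any, form its only child. A query $q$ returns $\mu_*$ if $W_2(q,\mu_*)\le(Q+1)r$. Otherwise it passes to the child, or stops if there is none.

If $R(S)>Qr$, the node stores a map $\chi$ given by Lemma \ref{cutlemma}. Its children are the sets $S\cap\chi^{-1}(0)$ and $S\cap\chi^{-1}(1)$, and the query passes to the child indexed by $\chi(q)$.

Every cloud returned is within $(Q+1)r\le C\varepsilon^{-1}\sqrt{\log s}\,r$ of $q$. Fix $q$ and $\mu\in P$ with $W_2(q,\mu)\le r$. We show, by induction on $n$, that a query starting at a node whose set has $n$ elements and contains $\mu$ returns a cloud with probability at least $n^{-\varepsilon}$.

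At a node of the first type, either $\mu_*$ is returned or, by the triangle inequality, $\mu$ lies outside the ball and belongs to the smaller set of the child. This also covers the case $n=1$. At a node of the second type, \eqref{separation} shows that $\chi(q)=\chi(\mu)$ with probability at least $1-\kappa\varepsilon$, and each child has at most $(1-\kappa)n$ elements. Since $(1-\kappa)^\varepsilon\le1-\kappa\varepsilon$, the probability of success is at least
\[
(1-\kappa\varepsilon)\big((1-\kappa)n\big)^{-\varepsilon}\ge n^{-\varepsilon},
\]
which completes the induction.

The data structure consists of $\lceil2N^\varepsilon\rceil$ independent trees, all of which are queried. It fails with probability at most $e^{-2}<\frac13$. Each tree has depth $O(\log N)$ and at most $2N$ nodes. The sets $S$ are discarded after preprocessing, so each node occupies space $(sd)^{O(1)}$. A query spends time $(sd)^{O(1)}$ at each node it visits, and each node is built in expected time $(Nsd)^{O(1)}$. The stated bounds follow. \qed

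\end{document}
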